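\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[Decorrelation of Hecke eigenforms]{Decorrelation of Hecke eigenforms on compact Shimura curves and on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $f'$ be orthogonal holomorphic Hecke eigenforms on a compact Shimura curve, and let $k$ be the larger of their weights. We prove, unconditionally and uniformly in the pair, that $f\overline{f'}$ tends weakly to zero as $k\to\infty$, with a saving of a power of $\log\log k$. We obtain the same result for Hecke spherical harmonics and for Hecke--Maass forms on compact Shimura curves. Earlier decorrelation theorems for holomorphic forms rely on the Fourier expansion at a cusp. In its place we use amplification with matrix-valued test functions, together with a log-free zero-density estimate for $L$-functions on ${\rm GL}_2$ and ${\rm GL}_3$.
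\end{abstract}

\maketitle

\section{Introduction and Results}

Distinct Hecke eigenforms are orthogonal, and one expects them to stay nearly orthogonal on every open subset of the surface that carries them. This is measured by the correlations
$$\langle \varphi f,f'\rangle=\int \varphi f\overline{f'},$$
where $f$ and $f'$ have norm one and $\varphi$ is a fixed function. The Cauchy--Schwarz inequality gives
\begin{equation}\label{trivial}
|\langle \varphi f,f'\rangle|\le \|\varphi\|_\infty .
\end{equation}
For arbitrary eigenfunctions nothing better holds, as one sees on the sphere from $\varphi=x+iy$ and the harmonics $(x+iy)^l$ and $(x+iy)^{l+1}$. For Hecke eigenforms one would like to replace the right side of \eqref{trivial} by a quantity that tends to zero with the frequency, for \emph{every} orthogonal pair. Such a bound is called a \emph{decorrelation estimate}. We prove one for the compact quotients that come from quaternion algebras. We first describe the setting.

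Let $B$ be a quaternion division algebra over $\mathbb{Q}$, definite or indefinite, and let $\mathcal{O}$ be an Eichler order in $B$ of reduced discriminant $N$. Let $G$ be the quotient of $B^\times$ by its centre, and let $K=\prod_pK_p$ be the image of $\widehat{\mathcal O}^\times$ in $G(\mathbb{A}_f)$. The spaces
$$X=G(\mathbb{Q})\backslash G(\mathbb{A}),\qquad Y=X/K$$
are compact, and we give them their invariant probability measures. If $B$ is indefinite then $Y=\Gamma\backslash{\rm PSL}_2(\mathbb{R})$, where $\Gamma$ comes from the units of norm one in $\mathcal{O}$, and $\Gamma\backslash\mathbb{H}$ is a \emph{Shimura curve}. If $\mathcal{O}$ is the order of Hurwitz quaternions then $Y=\Gamma\backslash {\rm SO}(3)$, where $\Gamma$ is the tetrahedral group.

The Lie algebra $\mathfrak g$ of $G(\mathbb{R})$ consists of the elements of trace zero in $B\otimes\mathbb{R}\subset M_2(\mathbb{C})$, and it carries the real form $(Z,Z')=\tr(ZZ')$. Fix an orthogonal basis $Z_1,Z_2,Z_3$ with $(Z_j,Z_j)=\epsilon_j=\pm1$. The Casimir operator is $\Omega=\sum_j\epsilon_jZ_j^2$. Fix also a constant $C_0$ and an element $\xi\in\mathfrak g$ with $(\xi,\xi)\ne0$.

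\begin{definition}\label{loc}
A smooth function $F$ on $Y$ with $\|F\|=1$ is a \emph{$k$-localised eigenform} if it is an eigenfunction of $\Omega$ and of the Hecke operators at all primes $p\nmid N$, and if
$$\|Z_jF-ik(\xi,Z_j)F\|\le C_0\sqrt k\qquad(j=1,2,3).$$
\end{definition}

The lift to $Y$ of a holomorphic Hecke eigenform of weight $k$ is of this kind. So is the microlocal lift of a Hecke--Laplace eigenfunction with eigenvalue $k^2$ (see Section \ref{apps}). We can now state our main theorem.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $k\ge16$, let $F$ and $F'$ be $k$-localised eigenforms, and let $\varphi\in C^1(Y)$ have mean zero. Then
$$\langle\varphi F,F'\rangle\ll E_k(\varphi),\qquad\text{where}\quad E_k(\varphi)=\frac{\|\varphi\|_\infty}{(\log\log k)^{c}}+\frac{\|\varphi\|_{C^1}}{k^{c}}.$$
The implied constant depends only on $\mathcal{O}$, $\xi$ and $C_0$.
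\end{theorem}

For holomorphic cusp forms on ${\rm SL}_2(\mathbb{Z})$, decorrelation was proved by Constantinescu \cite{C} and Huang \cite{H1}. Both follow the method of Holowinsky and Soundararajan \cite{HS}, which has two halves. One half combines Watson's formula \cite{Wa} with weak subconvexity, and it succeeds when the values $L(1,{\rm Sym}^2f)$ and $L(1,{\rm Sym}^2f')$ are not too small. The other half treats the remaining forms by sieving their Fourier coefficients. It has no counterpart on a compact surface, and Nelson \cite{N} explains why the natural substitute falls short. The recent effective equidistribution theorems for Maass forms in \cite{H2,Ze} also concern the modular surface.

\begin{remarks}
(i) Since the derivatives of $\varphi$ appear only in the second term of $E_k(\varphi)$, the function $\varphi$ may oscillate at a scale that is a small negative power of $k$.

(ii) The proof nowhere uses $F\ne F'$. On the diagonal the statement is the equidistribution of mass asked for in \cite{BSS,N}. Our applications concern the other pairs.

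(iii) The saving is small. The generalised Lindel\"of hypothesis predicts a power of $k$, and Theorem \ref{main} does not give a subconvex bound for the associated triple product $L$-functions.
\end{remarks}

We turn to the classical consequences of Theorem \ref{main}. The first is the compact analogue of the results of \cite{C,H1}.

\begin{theorem}\label{holo}
Let $B$ be indefinite. Let $F$ and $F'$ be the normalised lifts to $Y$ of holomorphic Hecke eigenforms for $\Gamma$ of weights $k\ge16$ and $k'\le k$. If $\langle F,F'\rangle=0$, then
$$\langle\varphi F,F'\rangle\ll E_k(\varphi)$$
for every $\varphi\in C^1(Y)$.
\end{theorem}

We next consider eigenfunctions of the Laplacian. On a compact Shimura curve, decorrelation without a rate can be deduced from Lindenstrauss's theorem \cite{L} and the mixing of the geodesic flow (compare \cite{Z2,BrL}). That argument is not available on the sphere, whose geodesic flow is periodic. The Hecke basis of spherical harmonics was studied from this point of view by B\"ocherer, Sarnak and Schulze-Pillot \cite{BSS}. Our result covers both surfaces.

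\begin{theorem}\label{laplace}
Let $\Sigma$ be a Shimura curve $\Gamma\backslash\mathbb{H}$, or the quotient $\Gamma\backslash S^2$ attached to the Hurwitz quaternions. Let $f$ and $f'$ be orthonormal Hecke--Laplace eigenfunctions on $\Sigma$ with eigenvalues $k^2$ and $k'^2$, where $k\ge16$ and $0\le k'\le k$. Then
$$\langle\varphi f,f'\rangle\ll E_k(\varphi)$$
for every $\varphi\in C^1(\Sigma)$.
\end{theorem}

Thus the off-diagonal entries of the matrix of $\varphi$ in the Hecke basis tend to zero at infinity, with no exceptional pairs. In particular short superpositions of eigenforms show no interference.

\begin{corollary}\label{super}
Let $f_1,\dots,f_n$ be orthonormal eigenforms as in Theorem \ref{holo} with weights at least $k\ge 16$, or as in Theorem \ref{laplace} with eigenvalues at least $k^2$. If $\sum_j|u_j|^2=1$, then
$$\int\varphi\,\Big|\sum_{j}u_jf_j\Big|^2=\sum_{j}|u_j|^2\int\varphi|f_j|^2+O\big(nE_k(\varphi)\big).$$
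\end{corollary}

The paper is organised as follows. Section \ref{prelim} collects the arithmetic and geometric lemmas, and attaches to the Hecke translates of $F$ a matrix-valued density $\cR(x)$. In Section \ref{densitysec} we show that $\cR$ is, in a mean sense, no larger than a power of $\log k$. This is where the zero-density estimate of Thorner and Zaman \cite{TZ} is used. Section \ref{proofsec} proves Theorem \ref{main}. A correlation between $F$ and $F'$ forces a slight concentration of $\cR$, each new range of primes squares the concentration, and after enough steps the bound of Section \ref{densitysec} is violated. Section \ref{apps} contains the proofs of the remaining statements.

Several ingredients are borrowed. The amplifier is that of Iwaniec and Sarnak \cite{IS}. Applying Hecke operators to a cut-off eigenfunction goes back to \cite{BoL,BrL}, and Lemma \ref{frost} is a variant of the theorem of Bourgain and Lindenstrauss \cite{BoL}. Regrouping a product of four automorphic forms, as we do in \eqref{key}, is familiar from Michel and Venkatesh \cite{MV}. Savings of size $1/p$ are accumulated over many primes in Holowinsky's sieve \cite{Ho} and in Tao's entropy decrement argument \cite{T}.

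\begin{notation}
Implied constants may depend on $\mathcal{O}$, $\xi$ and $C_0$, and $k$ is always taken to be large. The letters $p$ and $\ell$ denote primes, and $\theta=7/64$. An integral with no domain is over $X$. On a Hilbert space of dimension $D$ we write $\tau=D^{-1}\tr$. For Hermitian matrices, $A\le A'$ means that $A'-A$ is positive semidefinite.
\end{notation}

\section{Preliminaries}\label{prelim}

For $p\nmid N$ the set $G(\mathbb{Q}_p)/K_p$ is a $(p+1)$-regular tree. For $(n,N)=1$ let $\cS_n$ be the product, over $p^j\|n$, of the spheres of radius $j$ about the base points. We represent its elements by adeles that are trivial at the places not dividing $n$. Put
$$T(n)\Psi(x)=|\cS_n|^{-1/2}\sum_{\gamma\in\cS_n}\Psi(x\gamma),\qquad |\cS_n|=n\prod_{p\mid n}\Big(1+\frac1p\Big).$$
These operators are self-adjoint on functions invariant under $K_p$ for $p\mid n$, and they are multiplicative in $n$. Moreover
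\begin{equation}\label{hecke}
T(p)^2=1+\sqrt{\tfrac{p}{p+1}}\,T(p^2),\qquad T(p^2)^2=1+\tfrac{p-1}{\sqrt{p(p+1)}}\,T(p^2)+\sqrt{\tfrac{p}{p+1}}\,T(p^4).
\end{equation}

The space $L^2(X)$ is the direct sum of the lines spanned by $\chi\circ\nrd$, with $\chi^2=1$, and of infinite-dimensional irreducible representations $\sigma$. We identify $\sigma$ with its Jacquet--Langlands transfer to ${\rm GL}_2$, and we write $\mu_\sigma$ and $t_\sigma(n)$ for the eigenvalues of $\Omega$ and $T(n)$. If $\lambda_\sigma(p)$ is the $p$-th coefficient of $L(s,\sigma)$, then at unramified primes
\begin{equation}\label{KS}
t_\sigma(p)=\sqrt{\tfrac p{p+1}}\,\lambda_\sigma(p),\qquad t_\sigma(p^j)\ll_jp^{j\theta},
\end{equation}
the bound being that of Kim and Sarnak \cite{KS}.

For squarefree $q$ coprime to $N$ let $\cB_q=\prod_{p\mid q}\cB_p$, where $\cB_p$ is the ball of radius one in the tree. Let $\gamma,\gamma'\in\cB_q$, and let $d_p$ be their distance at $p$. Averaging over the groups $K_p$ shows that, for $\Psi$ and $\Psi'$ invariant under $K_p$ for all $p\mid q$,
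\begin{equation}\label{corr}
\int\langle\Psi(x\gamma),\Psi'(x\gamma')\rangle\,dx=\Big\langle\prod_{p\mid q}\phi_{d_p}(T(p))\Psi,\Psi'\Big\rangle,
\end{equation}
where, at the prime $p$,
$$\phi_0(t)=1,\qquad\phi_1(t)=\frac t{\sqrt{p+1}},\qquad\phi_2(t)=\frac{t^2-1}p.$$

Set $P=\sqrt{\log k}$. By a \emph{level} we mean a squarefree $q$, coprime to $N$, with no prime factor above $P$. Thus $q=k^{o(1)}$. Let $K(q)\subset K$ be the pointwise stabiliser of $\cB_q$.

Our first lemma contains everything that we need about $L$-functions. Fix a smooth $V\ge0$, supported in $[1/2,3]$, with $V\ge1$ on $[1,2]$. For $\nu=1,2$ put
$$m_\nu(\sigma,L)=\frac1L\sum_\ell V(\ell/L)\,t_\sigma(\ell^\nu)\log\ell .$$

\begin{lemma}\label{arith}
Let $\log k\le L\le k$.

\noindent (a) If $\sigma$ has a non-zero $K(q)$-fixed vector for some level $q$, then $m_\nu(\sigma,L)\ll\log(k+|\mu_\sigma|)$.

\noindent (b) Let $\alpha=10^{-14}$. There is a set $\mathcal{E}$ of $O(k^{1/1000})$ real numbers such that
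$$m_\nu(\sigma,L)\ll L^{-\alpha}\log k$$
whenever $\sigma$ has a non-zero $K$-fixed vector, $|\mu_\sigma|\le k^{10}$ and $\mu_\sigma\notin\mathcal{E}$.
\end{lemma}

\begin{proof}
(a) The analytic conductor of $\sigma$ satisfies $C(\sigma)\ll q^2(2+|\mu_\sigma|)$. The Hadamard factorisation of $L(s,\sigma\times\tilde\sigma)$ gives, for $\eta>0$ and a sum over unramified primes,
$$\sum_\ell\frac{\lambda_\sigma(\ell)^2\log\ell}{\ell^{1+\eta}}\ll\frac1\eta+\log C(\sigma)$$
(see \cite[Lemmas 2.1 and 2.3]{ST}). Take $\eta=1/\log L$ and use $t_\sigma(\ell^\nu)\ll1+\lambda_\sigma(\ell)^2$.

(b) At a prime where $B$ ramifies, $\sigma$ is a twist of the Steinberg representation. Hence $\sigma$ is not dihedral, and ${\rm Sym}^2\sigma$ is cuspidal on ${\rm GL}_3$ by \cite{GJ}. Both representations have analytic conductor at most $Q=k^{30}$, and either of them determines $\mu_\sigma$.

Let $N_\pi(\beta,T)$ count the zeroes of $L(s,\pi)$ with $\Re s>\beta$ and $|\Im s|\le T$. By \cite[Theorem 1.2]{TZ},
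$$\sum_{C(\pi)\le Q}N_\pi(\beta,T)\ll_n(QT)^{10^7n^4(1-\beta)},$$
where $\pi$ runs over the cuspidal representations of ${\rm GL}_n(\mathbb{A})$ with normalised unitary central character. Take $n=2,3$, $T=Q$ and $\beta=1-\alpha$. Let $\mathcal{E}$ consist of the numbers $\mu_\sigma$ for which $\sigma$ or ${\rm Sym}^2\sigma$ has a zero counted here. Then $|\mathcal{E}|\ll k^{1/1000}$.

Suppose that $\mu_\sigma\notin\mathcal{E}$, and let $\pi$ be $\sigma$ or ${\rm Sym}^2\sigma$. Write $\Lambda_\pi(n)$ for the coefficients of $-L'/L(s,\pi)$, and $\widetilde V$ for the Mellin transform of $V$. The explicit formula and the usual count of zeroes \cite[Theorem 5.11 and Proposition 5.7]{IK} give
$$\sum_n\Lambda_\pi(n)V(n/L)=-\sum_\rho\widetilde V(\rho)L^\rho+O(L^{1/2}\log k)\ll L^{1-\alpha}\log k.$$
Proper prime powers contribute $O(L^{1/2+2\theta})$. Finally, $t_\sigma(\ell^\nu)$ differs by $O(\ell^{2\theta-1})$ from the $\ell$-th coefficient of $L(s,{\rm Sym}^\nu\sigma)$.
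\end{proof}

\begin{lemma}[\bf Amplification]\label{amp}
Let $L\ge N$. Let $\Phi$ and $\Psi$ be square-integrable functions on $X$ with values in a Hilbert space, invariant under $K_\ell$ for all $\ell\in(L,2L]$. Suppose that $\|\Phi\|=1$ and that $\Phi$ is an eigenfunction of these $T(\ell)$. Then, with $\ell,\ell'\in(L,2L]$,
\begin{multline*}
|\langle\Psi,\Phi\rangle|^2\ll\frac{\log L}L\max_{\ell}\max_{j=0,2,4}|\langle T(\ell^j)\Psi,\Psi\rangle|\\
+\frac1{L^2}\sum_{\nu=1,2}\sum_{\ell\ne\ell'}(\log\ell)(\log\ell')\,|\langle T((\ell\ell')^\nu)\Psi,\Psi\rangle|.
\end{multline*}
\end{lemma}

\begin{proof}
Write $T(n)\Phi=t(n)\Phi$. By \eqref{hecke} there are $\nu\in\{1,2\}$ and a set $\mathcal{P}$ of $\gg L/\log L$ of these primes on which $|t(\ell^\nu)|\ge1/2$. The self-adjoint operator $\mathcal{A}=|\mathcal{P}|^{-1}\sum_{\ell\in\mathcal{P}}T(\ell^\nu)/t(\ell^\nu)$ fixes $\Phi$. Hence $|\langle\Psi,\Phi\rangle|^2\le\langle\mathcal{A}^2\Psi,\Psi\rangle$, and we expand the square using \eqref{hecke}.
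\end{proof}

From now on $F$ is a $k$-localised eigenform, with $T(p)F=\lambda_pF$ and $\Omega F=\mu F$. As $F$ is not constant we have $\lambda_p\ll p^\theta$, and Definition \ref{loc} gives $\mu\ll k^2$.

A \emph{system} of level $q$ is a map $\Theta$ from $X$ to a finite-dimensional Hilbert space $\cH$ with two properties. Its coordinates are linear combinations of the functions $F(x\gamma)$ with $\gamma\in\cB_q$, and $\Theta(xu)=\rho(u)^{-1}\Theta(x)$ for $u\in K$, where $\rho$ is a unitary representation of $K$. Its \emph{mean} is the matrix $\int\Theta\Theta^*$. The system is \emph{flat} if its mean is the identity. A \emph{test} for $\Theta$ is a measurable map $A$ from $X$ to the Hermitian operators on $\cH$ such that
$$\|A(x)\|\le1,\qquad A(xu)=\rho(u)^{-1}A(x)\rho(u).$$
The coordinates of a flat system are orthonormal. So in that case $\rho$ is contained in the permutation representation on $\cB_q$, and $D=\dim\cH\le q^2$.

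\begin{lemma}\label{flat}
Let $\Phi$ be a flat system of level $q$.

\noindent (a) We have $\Omega\Phi=\mu\Phi$, and $T(\ell)\Phi=\lambda_\ell\Phi$ for $\ell\nmid qN$. Also
$$\int|Z_j\Phi-ik(\xi,Z_j)\Phi|^2\le C_0^2Dk.$$

\noindent (b) If $A$ is a test for $\Phi$ and $\chi\ne1$, then $\int A(x)\chi(\nrd x)\,dx=0$.
\end{lemma}

\begin{proof}
The first two assertions are clear. The function $F^\circ=Z_jF-ik(\xi,Z_j)F$ has the same Hecke eigenvalues as $F$. By \eqref{corr} the Gram matrix of its translates is $\|F^\circ\|^2$ times that of the translates of $F$. This proves (a).

For (b), embed $\cH$ in $\mathbb{C}^{\cB_q}$. The entry of $A$ at $(\gamma,\gamma')$ is invariant under the common stabiliser of $\gamma$ and $\gamma'$ in $K$. This group contains $K_p$ for $p\nmid q$, and a conjugate of the diagonal subgroup of $K_p$ for $p\mid q$. Its reduced norms therefore cover $\widehat{\mathbb{Z}}^\times$, on which $\chi$ is non-trivial.
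\end{proof}

The next two lemmas show that a flat system cannot concentrate near certain subvarieties. Choose the embedding of $B\otimes\mathbb{R}$ in $M_2(\mathbb{C})$ so that the eigenlines of $\xi$ are the points $z_1=0$ and $z_2=1$ of $\mathbb{P}^1(\mathbb{C})$. Let $U$ be a compact neighbourhood of the identity in $G(\mathbb{R})$ on which $|hz_j-z_j|\le1/4$. Since $Y$ is compact, every $K$-invariant $\Psi\ge0$ satisfies
\begin{equation}\label{local}
\int_U\Psi(xh)\,dh\ll\int\Psi\qquad(x\in X).
\end{equation}

\begin{lemma}\label{frost}
Let $\Phi$ be a flat system of level $q$. Let $x\in X$, $z\in\mathbb{C}$, $j\in\{1,2\}$ and $0<\varepsilon<1$, and put $E=\{h\in U:|hz_j-z|\le\varepsilon\}$. Then
$$\int_E|\Phi(xh)|^2\,dh\ll qD\varepsilon^{1/10}.$$
\end{lemma}

\begin{proof}
Put $L=\varepsilon^{-1/9}$. By \eqref{local} we may assume that $\varepsilon$ is small and that $L>qN$. We claim that if $(n,N)=1$, $n\le(2L)^4$ and $h\in E$, then $O(d(n))$ elements $\gamma\in\cS_n$ satisfy $xh\gamma\in xEK$. Here $d(n)$ is the divisor function.

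Represent $x$ by $(x_\infty,x_f)$. For each such $\gamma$ there are $b\in B^\times$ and $h'\in E$ with $x_\infty h=bx_\infty h'$ and $x_f\gamma K=bx_fK$. The element $b$ determines $\gamma$. After scaling by a rational number, $b$ lies in the order $B\cap x_f\widehat{\mathcal O}x_f^{-1}$ and $\nrd b=\pm n$. The matrix $x_\infty^{-1}bx_\infty$ represents $hh'^{-1}$. Hence its entries are $O(\sqrt n)$, and it sends $v=(z,1)^t$ to within $O(\varepsilon\sqrt n)$ of the line $\mathbb{C}v$.

If $b$ and $b'$ are two such elements, then the corresponding conjugate of $bb'-b'b$ has entries $O(n)$ and sends $v$ to a vector of length $O(\varepsilon n)$. The integer $\nrd(bb'-b'b)$ is thus $O(\varepsilon n^2)=O(\varepsilon^{1/9})$, and so it vanishes. As $B$ is a division algebra, $b$ and $b'$ commute. All the elements $b$ are therefore integers of one quadratic field, with both conjugates of size $\asymp\sqrt n$. There are at most $d(n)$ ideals of norm $n$. Two admissible generators of the same ideal differ by a unit with bounded conjugates, and there are $O(1)$ such units. The claim follows.

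Let $\Psi$ be the restriction of $D^{-1/2}\Phi$ to $xEK$, and put $\eta=\|\Psi\|^2=\langle\Psi,D^{-1/2}\Phi\rangle$. Schur's test and the claim give $\langle T(n)\Psi,\Psi\rangle\ll d(n)n^{-1/2}\eta$ for the $n$ that occur in Lemma \ref{amp}. That lemma now yields $\eta\ll L^{-1}\log L$, and we conclude by \eqref{local}.
\end{proof}

For $h\in U$ write $\xi_h=h\xi h^{-1}$.

\begin{lemma}\label{pairs}
Let $\Phi$ be a flat system of level $q$. For $x\in X$, $t\in\mathbb{R}$ and $0<\varepsilon<1$ we have
$$\iint_{\substack{h,h'\in U\\|(\xi_h,\xi_{h'})-t|\le\varepsilon}}|\Phi(xh)|^2|\Phi(xh')|^2\,dh\,dh'\ll qD^2\varepsilon^{1/80}.$$
\end{lemma}

\begin{proof}
We may assume that $\varepsilon$ is small. Give $U$ the measure $D^{-1}|\Phi(xh)|^2dh$, whose mass is $O(1)$. With $u_j=hz_j$ and $v_j=h'z_j$, a direct calculation gives
$$(\xi_h,\xi_{h'})=(\xi,\xi)\left(1-2\,\frac{(u_1-v_1)(u_2-v_2)}{(u_1-u_2)(v_1-v_2)}\right).$$
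So there is a number $b\ll1$ such that the pairs in question satisfy
$$f_v(u):=(u_1-v_1)(u_2-v_2)-b(u_1-u_2)(v_1-v_2)\ll\varepsilon.$$
If $|b|\le\varepsilon^{1/4}$, then $u_j-v_j\ll\varepsilon^{1/8}$ for some $j$, and Lemma \ref{frost} gives the result.

Suppose that $|b|>\varepsilon^{1/4}$. By the Cauchy--Schwarz inequality it suffices to show that the triples $(u,v,v')$ with $f_v(u)\ll\varepsilon$ and $f_{v'}(u)\ll\varepsilon$ have measure $O(q\varepsilon^{1/40})$. Lemma \ref{frost} disposes of those with $|v_1-v_1'|\le\varepsilon^{1/4}$. Fix any other pair $v,v'$. The coefficient of $u_2$ in $f_v$ is $g_v=u_1-v_1+b(v_1-v_2)$, so $R=g_vf_{v'}-g_{v'}f_v$ is a polynomial in $u_1$ alone, of degree at most two. Setting $u_1=u_2=v_1$ we find that
$$|R(v_1)|=|b(v_1-v_2)(v_1-v_1')(v_1-v_2')|\gg\varepsilon^{1/2}.$$
On the other hand $R(u_1)\ll\varepsilon$. Hence some root $z$ of $R$ satisfies $u_1-z\ll\varepsilon^{1/4}|v_1-z|$, and therefore $u_1-z\ll\varepsilon^{1/4}$. Another application of Lemma \ref{frost} completes the proof.
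\end{proof}

\section{The density matrix lemma}\label{densitysec}

Fix a smooth probability density $\omega$ on $U$, supported within distance $k^{-1/10000}$ of the identity, with $\|\omega\|_{C^2}\ll\Delta:=k^{1/2000}$. For any function $\Theta$ on $X$ write $\Theta_h(x)=\Theta(xh)$. The \emph{density matrix} of a system $\Theta$ is
$$\cR(x)=\cR_\Theta(x)=\int_U\Theta_h(x)\Theta_h(x)^*\,\omega(h)\,dh.$$
It is positive semidefinite, and its integral is the mean of $\Theta$. The aim of this section is the following bound.

\begin{lemma}[\bf Density matrix]\label{density}
For every flat system, $\int\tau(\cR^{1+\alpha/8})\ll\log k$.
\end{lemma}

Let $\Phi$ be a flat system. Moving derivatives onto $\omega$ and using \eqref{local}, we see that $\cR$ and its derivatives of order at most two have norm $O(D\Delta)$. In particular $\|\cR\|\le k^{1/1000}$. For $\Lambda\ge1$ put
$$a(x)=\Lambda\cR(x)\big(\Lambda+\cR(x)\big)^{-2},\qquad H(x;h,h')=\big\langle a(x)\Phi_h(x),a(x)\Phi_{h'}(x)\big\rangle.$$
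Then $a^2$ is a test for $\Phi$. It is a fixed polynomial in $(1+\cR/\Lambda)^{-1}$, so its derivatives of order at most two are $O((D\Delta)^2)$. The function $H$ is $K$-invariant in $x$. We measure it in $L^2$ with respect to $\omega(h)\omega(h')\,dx\,dh\,dh'$, and we let $\Omega$ and $T(n)$ act on the variable $x$.

\begin{lemma}\label{atoms}
We have $\|\Omega H\|\ll k^3$. The projection of $H$ on any one eigenspace of $\Omega$ has squared norm $O(k^{-1/500})$.
\end{lemma}

\begin{proof}
Let $\varrho^2=\sum_j|Z_j\Phi-ik(\xi,Z_j)\Phi|^2$. This function is $K$-invariant, and $\int\varrho^2\ll Dk$ by Lemma \ref{flat}. Since $Z(\Phi_h)=((h^{-1}Zh)\Phi)_h$, we have
$$Z_j(\Phi_h)=ik(\xi_h,Z_j)\Phi_h+O(\varrho_h).$$
Put $\mu(h,h')=2\mu+2k^2(\xi_h,\xi_{h'})$. The product rule gives
$$\Omega H-\mu(h,h')H\ll(D\Delta)^2\big(k|\Phi_h||\Phi_{h'}|+k\varrho_h|\Phi_{h'}|+k|\Phi_h|\varrho_{h'}+\varrho_h\varrho_{h'}\big).$$
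By \eqref{local} the squared norm of the left side is $O((D\Delta)^6k^3)$. This implies the first assertion.

Now consider the eigenvalue $\mu_0$. The pairs $(h,h')$ with $|\mu(h,h')-\mu_0|>2k^{7/4}$ contribute $O((D\Delta)^6k^{-1/2})$ to the squared norm of the projection. For the other pairs we use $|H|\le|\Phi_h||\Phi_{h'}|$ and Lemma \ref{pairs} with $\varepsilon=k^{-1/4}$. They contribute $O(qD^2\Delta^2k^{-1/320})$. Both quantities are $O(k^{-1/500})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{density}]
Put $\eta=\int\tau(a^2\cR)$, so that $\eta\le1$. We shall show that
\begin{equation}\label{tail}
\eta\ll\Lambda^{-\alpha/4}\log k\qquad(1\le\Lambda\le k^{1/1000}).
\end{equation}
Since $a\ge2/9$ on the eigenspaces of $\cR$ with eigenvalue in $[\Lambda,2\Lambda]$, the lemma follows on summing over powers of two. We may assume that $L:=\sqrt\Lambda$ is at least $\log k$.

Regard $D^{-1/2}\Phi_h(x)$ and $\Psi=D^{-1/2}a(x)^2\Phi_h(x)$ as functions of $x$ with values in $L^2(U,\omega;\cH)$. The first has norm one, and their inner product is $\eta$. We apply Lemma \ref{amp} to them. Let
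$$\mathcal{K}(y,x)=\int_Ua(y)\Phi_h(y)\Phi_h(x)^*a(x)\,\omega(h)\,dh.$$
Then
$$\langle T(n)\Psi,\Psi\rangle=|\cS_n|^{-1/2}\sum_{\gamma\in\cS_n}\int\tau\big(a(x)a(x\gamma)\,\mathcal{K}(x\gamma,x)\big)\,dx.$$
The squared Hilbert--Schmidt norms of $a(x)a(y)$ and of $\mathcal{K}(y,x)$ are
$$\tr\big(a(x)^2a(y)^2\big)\qquad\text{and}\qquad\iint H(y;h,h')\overline{H(x;h,h')}\,\omega(h)\omega(h')\,dh\,dh'.$$
The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{key}
|\langle T(n)\Psi,\Psi\rangle|^2\le S_1(n)S_2(n),
\end{equation}
where
$$S_1(n)=\int\tau\big(a^2\,T(n)(a^2)\big)\ge0,\qquad S_2(n)=D^{-1}\langle T(n)H,H\rangle\ge0.$$

We expand both factors spectrally. For every $n$ that occurs below we have $|\cS_n|^{1/2}\ll L^2=\Lambda$. From $a^2\le\cR/\Lambda$ and $a^2\le 1$ we obtain $\int a^2\le1/\Lambda$ and $\int\tau(a^4)\le1/\Lambda$. Hence Lemma \ref{flat}(b) gives
$$S_1(n)=\sum_\sigma p_\sigma t_\sigma(n)+O(1/\Lambda),$$
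where $p_\sigma\ge0$, $\sum p_\sigma\le1/\Lambda$, and only $\sigma$ with a $K(q)$-fixed vector occur. The bound for the derivatives of $a^2$ shows that $\sum p_\sigma\mu_\sigma^2\ll k$.

Next, $a^2\cR\le\Lambda$ gives $D^{-1}\|H\|^2=\int\tau(a^4\cR^2)\le\Lambda$. By Lemma \ref{atoms}, the components of $H$ whose Casimir eigenvalue lies in $\mathcal{E}\cup\{0\}$, or exceeds $k^{10}$ in size, have total squared norm $O(k^{-1/1000})$. On them we bound $T(n)$ trivially by $|\cS_n|^{1/2}$. Thus
$$S_2(n)=\sum_\sigma p_\sigma't_\sigma(n)+O(1),$$
where $p'_\sigma\ge0$, $\sum p'_\sigma\le\Lambda$, and Lemma \ref{arith}(b) applies to every $\sigma$ that occurs.

By \eqref{KS} and \eqref{key}, the first term in Lemma \ref{amp} is $O(L^{4\theta-1}\log L)$. For each $\nu$, the second term is at most $(\Sigma_1\Sigma_2)^{1/2}$, where
$$\Sigma_j=\frac1{L^2}\sum_{\ell\ne\ell'}V(\ell/L)V(\ell'/L)(\log\ell)(\log\ell')\,S_j((\ell\ell')^\nu).$$
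The same average of $t_\sigma((\ell\ell')^\nu)$ is at most $m_\nu(\sigma,L)^2$, because the omitted terms $\ell=\ell'$ are squares. Lemma \ref{arith} now gives
$$\Sigma_1\ll\Lambda^{-1}\log^2k,\qquad\Sigma_2\ll\Lambda L^{-2\alpha}\log^2k.$$
Therefore $\eta^2\ll L^{-\alpha}\log^2k$, which is \eqref{tail}.
\end{proof}

\section{Proof of the decorrelation theorem}\label{proofsec}

\subsection{A measure of concentration}
Put $\kappa=\alpha/(8+\alpha)$. For a level $q$ and $0<\delta\le1$, let $M(q,\delta)$ be the least $M\ge1$ such that
$$\int\tau(A\cR_\Phi)\le M\beta^\kappa$$
for every flat system $\Phi$ of level $q$, every $\beta\ge\delta$, and every test $A\ge0$ with $\int A\le\beta I$. H\"older's inequality for traces and Lemma \ref{density} give
\begin{equation}\label{top}
M(q,\delta)\ll\log k.
\end{equation}

We shall need to use $M(q,\delta)$ for systems that are not flat. Let $w\ge0$ be a matrix of trace one. Let $w_j$ be the sum of its eigenvalues in $(2^{-j-1},2^{-j}]$, and set $S(w)=(\sum_jw_j^{1/4})^2$.

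\begin{lemma}\label{transfer}
Let $\Theta$ be a system of level $q$ whose mean $w$ has trace one. Let $A$ be a test for $\Theta$, and let $\beta\ge\delta$. Suppose either that $A\ge0$ and $\int\tr(Aw)\le\beta$, or that $\int\tr(A^2w)\le\beta$. Then
$$\int\tr(A\cR_\Theta)\ll M(q,\delta)S(w)\beta^\kappa.$$
\end{lemma}

\begin{proof}
Write $M=M(q,\delta)$. For $A\ge0$ the quantity $(\int\tr(A\cR_\Theta))^{1/2}$ is a seminorm in $\Theta$.

First let $\Phi$ be flat, and let $A\ge0$ satisfy $\int\tau(A)\le\beta$. The matrix $\int A$ commutes with $\rho$. Let $Q_0$ be its spectral projection for $[0,\beta]$, and let $Q_i$ be that for $(2^{i-1}\beta,2^i\beta]$. Then $\tau(Q_i)\le2^{1-i}$. On the range of $Q_i$ the system $Q_i\Phi$ is flat, and $Q_iAQ_i$ is a test for it. Hence
\begin{equation}\label{step}
\Big(\int\tau(A\cR_\Phi)\Big)^{1/2}\le\sum_{i\ge0}\big(2^{1-i}M(2^i\beta)^\kappa\big)^{1/2}\ll(M\beta^\kappa)^{1/2}.
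\end{equation}

Now assume the first hypothesis of the lemma. Let $Q'_j$ be the spectral projection of $w$ for $(2^{-j-1},2^{-j}]$, and let $D_j$ be its rank, so that $w_j\le2^{-j}D_j\le2w_j$. The system $\Phi_j=w^{-1/2}Q_j'\Theta$ is flat. The map $A_j=2^jQ'_jw^{1/2}Aw^{1/2}Q'_j$ is a test for it, with $\int\tau(A_j)\le\beta/w_j$. By \eqref{step},
$$\int\tr(A\cR_{Q_j'\Theta})=2^{-j}D_j\int\tau(A_j\cR_{\Phi_j})\ll Mw_j(\beta/w_j)^\kappa\le M\beta^\kappa w_j^{1/2}.$$
Summing the square roots gives the result.

Under the second hypothesis, let $A^{(i)}(x)$ be the spectral projection of $|A(x)|$ for $(2^{-i-1},1]$. Then $\pm A\le\sum_{i\ge0}2^{-i}A^{(i)}$ and $\int\tr(A^{(i)}w)\le4^{i+1}\beta$. Since $\kappa<1/2$, the first case gives the result again.
\end{proof}

\subsection{Blocks of primes}
Let $p_0\ge N$ be a large constant. For $\ell>p_0$ put
$$c_\ell=\sqrt{1+\lambda_\ell^2},\qquad m_\ell=\ell+1+c_\ell^2,\qquad\varpi_\ell=c_\ell^2/m_\ell.$$
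We may assume that $m_\ell\le2\ell$ and $\varpi_\ell\le1/20$. A \emph{block} is a set $\cL$ of primes in $(p_0,P]$ on which $c_\ell$ varies by a factor of at most two. Its \emph{weight} is $s(\cL)=\sum_{\ell\in\cL}\varpi_\ell$.

Any set of primes in $(p_0,P]$ with $\sum1/\ell\ge3s$ contains a block with
\begin{equation}\label{select}
s\le s(\cL)\le s+1/20.
\end{equation}
Indeed, $\varpi_\ell\ge4^i/(2\ell)$ when $2^i\le c_\ell<2^{i+1}$. If each of these classes had weight below $s$, then $\sum1/\ell$ would be below $8s/3$.

Fix a block $\cL$ and put $r=\prod_{\ell\in\cL}\ell$. Define $\jmath$ on $\cB_\ell$ to be $c_\ell/\sqrt{m_\ell}$ at the centre and $1/\sqrt{m_\ell}$ elsewhere, and extend it multiplicatively to $\cB_r$. The map
$$J\Psi(x)=\big(\jmath(\gamma)\Psi(x\gamma)\big)_{\gamma\in\cB_r}$$
is an isometry on functions invariant under the groups $K_\ell$, $\ell\in\cL$. By \eqref{corr}, for matrices $R_\ell$ indexed by $\cB_\ell$,
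\begin{equation}\label{symbol}
\Big\langle\big(\textstyle\bigotimes_\ell R_\ell\big)J\Psi,J\Psi\Big\rangle=\Big\langle\prod_\ell\widehat R_\ell(T(\ell))\Psi,\Psi\Big\rangle,
\end{equation}
where
$$\widehat R_\ell(t)=\sum_{\gamma,\gamma'\in\cB_\ell}R_\ell(\gamma,\gamma')\jmath(\gamma)\jmath(\gamma')\phi_{d(\gamma,\gamma')}(t).$$
In $\mathbb{C}^{\cB_\ell}$ let $e_0$ be the indicator of the centre, and let $e_1$ be $(\ell+1)^{-1/2}$ times the indicator of the other vertices. The matrices $e_0e_0^*$, $e_0e_1^*$, $e_1e_1^*$ and $I$ have symbols $c_\ell^2/m_\ell$, $c_\ell t/m_\ell$, $t^2/m_\ell$ and $1$.

Let $\Phi$ be a flat system whose level $q$ is coprime to $r$. Then $\Theta=D^{-1/2}J\Phi$ is a system of level $qr$. By \eqref{corr} its mean is
\begin{equation}\label{mean}
w=D^{-1}I\otimes\bigotimes_{\ell\in\cL}w^{(\ell)},\qquad w^{(\ell)}(\gamma,\gamma')=\jmath(\gamma)\jmath(\gamma')\phi_{d(\gamma,\gamma')}(\lambda_\ell).
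\end{equation}
Each $w^{(\ell)}$ has trace one. The non-zero eigenvalues of $m_\ell w^{(\ell)}$ are $1+(1-\lambda_\ell^2)/\ell\asymp1$, taken $\ell$ times, and $c_\ell^2+\lambda_\ell^2\asymp c_\ell^2$, taken once. Consider the eigenvalues of $w$ with exactly $i$ factors of the second kind. As $\cL$ is a block, they lie in $O(i+1)$ dyadic intervals. Their sum is at most $\min\{1,(2s(\cL))^i/i!\}$. It follows that
\begin{equation}\label{Sw}
S(w)\ll(1+s(\cL))^4.
\end{equation}

\subsection{A correlation produces concentration}
Let $F'$ be a second $k$-localised eigenform, with Hecke eigenvalues $\lambda'_\ell$. Let $\varphi$ be a function on $Y$ of mean zero with $|\varphi|\le1$, and put
$$\mathcal{I}=\int_U\int_X\varphi(x)F_h(x)\overline{F'_h(x)}\,dx\,\omega(h)\,dh.$$

\begin{lemma}\label{seed}
Let $\cL$ be a block on which $|\lambda_\ell|\le|\lambda'_\ell|$, and let $e^{-s(\cL)/3}\le\delta\le1$. Then
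$$|\mathcal{I}|^2\ll M(r,\delta)(1+s(\cL))^4\delta^\kappa.$$
\end{lemma}

\begin{proof}
Define a unit vector and an orthogonal projection by
$$v_\ell=\frac{\lambda'_\ell e_0-c_\ell e_1}{(c_\ell^2+\lambda_\ell'^2)^{1/2}},\qquad Q=\bigotimes_{\ell\in\cL}(I-v_\ell v_\ell^*).$$
The relations $T(\ell)F'=\lambda'_\ell F'$ say exactly that $QJF'=JF'$. Let $\boldsymbol\varphi(x)$ be the diagonal matrix with entries $\varphi(x\gamma)$, $\gamma\in\cB_r$. Since $J$ is an isometry,
$$\mathcal{I}=\int_U\langle Q\boldsymbol\varphi JF_h,JF'_h\rangle\,\omega(h)\,dh,\qquad\text{and so}\qquad|\mathcal{I}|^2\le\int\tr(A\cR_{JF}),$$
where $A=\boldsymbol\varphi^*Q\boldsymbol\varphi\ge0$ is a test for $JF$.

The mean $w$ of $JF$ is given by \eqref{mean} with $D=1$. By \eqref{corr},
$$\int\tr(Aw)=\Big\langle\prod_\ell f_\ell(T(\ell))\varphi,\varphi\Big\rangle,$$
where
\begin{align*}
f_\ell(t)&=1-\sum_{\gamma,\gamma'\in\cB_\ell}v_\ell(\gamma)v_\ell(\gamma')w^{(\ell)}(\gamma,\gamma')\phi_{d(\gamma,\gamma')}(t)\\
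&=1-\frac{\varpi_\ell}{c_\ell^2+\lambda_\ell'^2}\left(1+\lambda_\ell'^2-\frac{2\lambda_\ell\lambda'_\ell t}{\sqrt{\ell+1}}+\frac{(\lambda_\ell^2-1)(t^2-1)}\ell\right).
\end{align*}
The function $\varphi$ is $K$-invariant and has mean zero, so it is orthogonal to every $\chi\circ\nrd$. Thus only $t\ll\ell^\theta$ occur. For these the last bracket is $(1+\lambda_\ell'^2)(1+O(\ell^{2\theta-1/2}))$. Our hypothesis gives
$$\frac12\le\frac{1+\lambda_\ell'^2}{c_\ell^2+\lambda_\ell'^2}\le1.$$
Hence $0\le f_\ell(t)\le1-\varpi_\ell/3$ when $p_0$ is large, and $\int\tr(Aw)\le\delta$. Now apply Lemma \ref{transfer} and \eqref{Sw}.
\end{proof}

The saving $\delta^\kappa$ available here is only a power of $\log\log k$, so \eqref{top} cannot be used directly. The next step closes this gap.

\subsection{Squaring the concentration}

\begin{lemma}\label{square}
Let $n\ge1$ be an integer, and let $L$ be large in terms of $n$ and $p_0$, with $L^{4/3}\le P$. Let $q$ be a level with no prime factor above $L$, and let $L^{-n/4}\le\delta\le1$. Then there is a level $q'$, with no prime factor above $L^{4/3}$, such that
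$$M(q,\delta)^2\ll_nM(q',\delta^2).$$
\end{lemma}

\begin{proof}
In this proof implied constants may depend on $n$. By \eqref{select} and Mertens' theorem there is a block $\cL\subset(L,L^{4/3}]$ with $1/20\le s(\cL)\le1/10$. It has more than $2n$ elements. We take $q'=qr$.

Let $\Phi$ be flat of level $q$, and let $A\ge0$ be a test with $\int A\le\beta I$, where $\delta\le\beta\le1$. Put $\eta=\int\tau(A\cR_\Phi)$. As $\eta\le1$ for every test, it suffices to prove that
\begin{equation}\label{goal}
\eta^2\ll M(q',\delta^2)\beta^{2\kappa}.
\end{equation}

For $\ell\in\cL$ define
$$\Pi_\ell=e_0e_0^*+e_1e_1^*,\qquad N_\ell=\frac{\lambda_\ell}{c_\ell}(e_0e_1^*+e_1e_0^*)-e_1e_1^*+\frac{I-e_0e_0^*}{\ell+1},$$
and set
$$\cW=\sum_{\substack{\mathcal{J}\subset\cL\\|\mathcal{J}|=2n}}\ \bigotimes_{\ell\in\mathcal{J}}N_\ell\otimes\bigotimes_{\ell\notin\mathcal{J}}(I-\Pi_\ell).$$
The matrix $N_\ell$ has zero diagonal. Hence $\cW(\gamma,\gamma')=0$ unless $\gamma$ and $\gamma'$ differ at $2n$ primes or more. Also $N_\ell$ commutes with $\Pi_\ell$, has norm at most $3$ on the range of $\Pi_\ell$, and equals $1/(\ell+1)$ on its kernel. Consider the joint eigenspace on which $\Pi_\ell=1$ exactly for $\ell\in\mathcal{J}_0$. Only the sets $\mathcal{J}\supset\mathcal{J}_0$ act on it, and so
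$$\|\cW\|\le3^{2n}\prod_{\ell\in\cL}\Big(1+\frac1{\ell+1}\Big)\ll1.$$

Let $\Psi=D^{-1/2}A(x)\Phi_h(x)$, regarded as a function of $x$ with values in $L^2(U,\omega;\cH)$. We estimate $\langle\cW J\Psi,J\Psi\rangle$ from below and from above.

\smallskip\noindent{\it The lower bound.} The symbols of $I-\Pi_\ell$ and $N_\ell$ at $t_\ell$ are
$$b_\ell=1-\frac{c_\ell^2+t_\ell^2}{m_\ell}\qquad\text{and}\qquad n_\ell=\frac{1+2\lambda_\ell t_\ell-t_\ell^2}{m_\ell}.$$
On the one-dimensional spectrum $t_\ell^2=\ell+1$. Then every $b_\ell$ vanishes, and so does the symbol of $\cW$. On the rest of the spectrum $1/2\le b_\ell\le1$, and the symbol of $\cW$ is
$$\prod_{\ell\in\cL}b_\ell\sum_{|\mathcal{J}|=2n}\prod_{\ell\in\mathcal{J}}y_\ell,\qquad y_\ell=n_\ell/b_\ell\ll\ell^{2\theta-1}.$$
The $y_\ell$ are real. Their power sums $\mathfrak p_i$ satisfy $\mathfrak p_2\ll L^{-1/2}$, and $|\mathfrak p_i|\le\mathfrak p_2^{i/2}$ for $i\ge2$. By Newton's identities and Young's inequality,
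$$\sum_{|\mathcal{J}|=2n}\prod_{\ell\in\mathcal{J}}y_\ell\ge\frac{\mathfrak p_1^{2n}}{2\,(2n)!}-O(L^{-n/2}).$$
The symbol is therefore at least $-O(L^{-n/2})$ on the whole spectrum. At the point $t_\ell=\lambda_\ell$ we have $n_\ell=\varpi_\ell$, so $\mathfrak p_1\ge1/20$ and $\prod b_\ell\ge4/5$. There the symbol is $\gg1$.

Now $\|\Psi\|\le1$, and $\Psi$ has inner product $\eta$ with the unit vector $D^{-1/2}\Phi_h$, whose eigenvalues are the $\lambda_\ell$. By \eqref{symbol},
\begin{equation}\label{lower}
\eta^2\ll|\langle\cW J\Psi,J\Psi\rangle|+L^{-n/2}.
\end{equation}

\smallskip\noindent{\it The upper bound.} Let $\Theta=D^{-1/2}J\Phi$, with mean $w$ as in \eqref{mean}. Let $\mathbf{A}(x)$ be the block diagonal matrix with blocks $A_\gamma=A(x\gamma)$, $\gamma\in\cB_r$, and put $A'=\mathbf{A}\cW\mathbf{A}$. A constant multiple of $A'$ is a test for $\Theta$, and
$$\langle\cW J\Psi,J\Psi\rangle=\int\tr(A'\cR_\Theta).$$
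With $w_{\cL}=\bigotimes_\ell w^{(\ell)}$ we have
\begin{equation}\label{triple}
\int\tr(A'^2w)=\sum_{\gamma_1,\gamma_2,\gamma_3}\cW(\gamma_1,\gamma_2)\cW(\gamma_2,\gamma_3)w_{\cL}(\gamma_3,\gamma_1)\int\tau(A_{\gamma_1}A_{\gamma_2}^2A_{\gamma_3}).
\end{equation}

For $t\ll\ell^\theta$ both $|\phi_1(t)|$ and $|\phi_2(t)|$ are at most $\ell^{-1/4}$. Suppose that $\cW(\gamma,\gamma')\ne0$. Using $0\le A\le I$, then \eqref{corr} and Lemma \ref{flat}(b), we get
$$\int\tau(A_\gamma^2A_{\gamma'}^2)\le\int\tau(A_\gamma A_{\gamma'})\le\beta^2+L^{-n/2}\le2\beta^2.$$
By the Cauchy--Schwarz inequality, each integral that contributes to the right side of \eqref{triple} is at most $2\beta^2$ in absolute value.

It remains to sum the coefficients. Put $\Pi_\ell^+=(e_0+e_1)(e_0+e_1)^*$. For some constant $C$, the entries of $\cW$ are bounded in absolute value by those of $\bigotimes(I+C\Pi_\ell^+)$, and the entries of $w^{(\ell)}$ by those of $m_\ell^{-1}(I+Cc_\ell^2\Pi_\ell^+)$. So the absolute values of the coefficients in \eqref{triple} have sum at most
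$$\prod_{\ell\in\cL}\frac{\tr\big((I+C\Pi_\ell^+)^2(I+Cc_\ell^2\Pi_\ell^+)\big)}{m_\ell}=\prod_{\ell\in\cL}\big(1+O(\varpi_\ell)\big)\ll1.$$
Thus $\int\tr(A'^2w)\ll\beta^2$. Lemma \ref{transfer} and \eqref{Sw} give
$$\langle\cW J\Psi,J\Psi\rangle\ll M(q',\delta^2)\beta^{2\kappa}.$$
Since $L^{-n/2}\le\beta^2$, this and \eqref{lower} prove \eqref{goal}.
\end{proof}

\subsection{Completion of the proof}
We may assume that $\|\varphi\|_\infty=1$. By the invariance of the measure and the support of $\omega$,
\begin{equation}\label{unsmooth}
\langle\varphi F,F'\rangle=\mathcal{I}+O\big(k^{-1/10000}\|\varphi\|_{C^1}\big).
\end{equation}
Put
$$s=\tfrac1{12}\log\log\log k,\qquad\delta_0=e^{-s/3}=(\log\log k)^{-1/36},\qquad\delta_i=\delta_0^{2^i}.$$
Let $m$ be the least integer with $\delta_m\le(\log k)^{-2/\kappa}$. Then $\delta_m\ge P^{-8/\kappa}$ and $2^m\le\log\log k$. For $0\le i\le m$ set $P_i=P^{(3/4)^{m-i}}$. We have
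$$\delta_i=\delta_m^{2^{i-m}}\ge P_i^{-8/\kappa},\qquad\log P_0\ge\tfrac12(\log\log k)^{0.58},$$
the latter because $3/4>2^{-0.42}$.

By Mertens' theorem $\sum_{p_0<\ell\le P_0}1/\ell\ge6s$. We may interchange $F$ and $F'$, replacing $\varphi$ by $\overline\varphi$. So we may suppose that the primes in this range with $|\lambda_\ell|\le|\lambda'_\ell|$ satisfy $\sum1/\ell\ge3s$. Choose among them a block as in \eqref{select}, and let $q_0$ be its product. Lemma \ref{seed} gives
\begin{equation}\label{start}
|\mathcal{I}|^2\ll M(q_0,\delta_0)\,s^4\delta_0^\kappa.
\end{equation}

Apply Lemma \ref{square} with $n=\lceil32/\kappa\rceil$ and $L=P_0,P_1,\dots,P_{m-1}$ in turn. We obtain levels $q_1,\dots,q_m$ and a constant $C\ge1$ such that
$$M(q_i,\delta_i)^2\le CM(q_{i+1},\delta_{i+1})\qquad(0\le i<m).$$
Together with \eqref{top} this yields
$$M(q_0,\delta_0)\le CM(q_m,\delta_m)^{2^{-m}}\ll(\log k)^{2^{-m}}\le\delta_0^{-\kappa/2}.$$
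By \eqref{start} we have $\mathcal{I}\ll s^2(\log\log k)^{-\kappa/144}$. In view of \eqref{unsmooth}, Theorem \ref{main} holds with $c=\kappa/200$. \qed

\section{Applications}\label{apps}

Let $W\in\mathfrak g$ generate the rotations about the base point of $\mathbb{H}$ or $S^2$ at unit speed. Let $X_1,X_2\in\mathfrak g$ be orthogonal to $W$ and give an orthonormal frame at the base point. We orient them so that $X_\pm=X_1\pm iX_2$ changes the eigenvalue of $W$ by $\pm i$. The adjoint of $X_+$ is $-X_-$.

In both theorems below the two forms are orthogonal. Subtracting a constant from $\varphi$, we may therefore assume that $\varphi$ has mean zero.

\begin{proof}[Proof of Theorem \ref{holo}]
With a suitable choice of sign for $W$ we have $WF=\frac{ik}2F$ and $X_-F=0$. The commutation relations then give $\|X_+F\|^2\ll k$. The same holds for $F'$ with $k'$ in place of $k$. If $k-k'>\sqrt k$, then integrating by parts along $W$ gives
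$$(k-k')\langle\varphi F,F'\rangle\ll\|\varphi\|_{C^1},$$
which suffices. Otherwise $F$ and $F'$ are both $k$-localised, with $\xi$ a fixed multiple of $W$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{laplace}]
Green's identity gives $(k^2-k'^2)\langle\varphi f,f'\rangle\ll(k+k')\|\varphi\|_{C^1}$. So we may assume that $k-k'\le k^{1/4}$. We use the microlocal lift of Zelditch and Wolpert \cite{Z1,Wo}.

Let $F_0$ be the lift of $f$ to $Y$, and put $n=\lfloor\sqrt k\rfloor$. Applying $X_+$ repeatedly produces orthonormal functions $F_0,\dots,F_n$ with the same Hecke and Casimir eigenvalues. They satisfy
$$WF_j=ijF_j,\qquad X_+F_j=\alpha_jF_{j+1},\qquad X_-F_{j+1}=-\alpha_jF_j,$$
where $\alpha_j=(k^2\pm j(j+1))^{1/2}=k+O(1)$. The sign is $+$ for $\mathbb{H}$ and $-$ for $S^2$. Define $F'_j$ and $\alpha'_j=k+O(k^{1/4})$ from $f'$ in the same way. Integration by parts gives
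$$\alpha_j\langle\varphi F_{j+1},F'_{j+1}\rangle=\alpha'_j\langle\varphi F_j,F'_j\rangle+O(\|\varphi\|_{C^1}).$$
Hence
\begin{equation}\label{ladder}
\langle\varphi F_j,F'_j\rangle=\langle\varphi f,f'\rangle+O(k^{-1/4}\|\varphi\|_{C^1})\qquad(0\le j\le n).
\end{equation}

Put $u_j=\sqrt{2/n}\,\sin(\pi j/n)$, and let $F=\sum u_jF_j$ and $F'=\sum u_jF'_j$. We have $\sum u_j^2=1$ and $\sum(u_j-u_{j-1})^2\ll n^{-2}$. It follows that $WF$ and $X_\pm F\mp kF$ have norm $O(\sqrt k)$, and the same is true for $F'$. Thus $F$ and $F'$ are $k$-localised, with $\xi$ a fixed multiple of $X_2$. Since $W\varphi=0$,
$$\langle\varphi F,F'\rangle=\sum_ju_j^2\langle\varphi F_j,F'_j\rangle.$$
The result follows from \eqref{ladder} and Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{super}]
Expand the square. By Theorem \ref{holo} or Theorem \ref{laplace}, the off-diagonal terms contribute $O\big((\sum|u_j|)^2E_k(\varphi)\big)$, and $(\sum|u_j|)^2\le n$.
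\end{proof}

\end{document}
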